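\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathsf T}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\vm}{v_{\min}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Sharp Rates for Primal-dual Methods in\\ Regularized Markov Decision Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Li, Yu, Ying, and Dhillon introduced an interpolating natural gradient method for the primal-dual form of entropy regularized Markov decision processes. They proved that its continuous-time flow converges, with an unspecified local exponential rate. We prove global non-asymptotic bounds for the flow and for the unmodified discrete algorithm. For every decision process and every interpolation parameter, the rates match lower bounds for the method up to absolute constants. This identifies the best interpolation parameter and shows when interpolation accelerates convergence and when it slows it down. With sampled transitions, the last iterate has squared error $\widetilde O(1/N)$, and the averaged value iterate has a minimax optimal leading error term. The proofs rest on one new strict Lyapunov function.
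\end{abstract}

\section{Introduction}

\subsection{Setup}
Let $(S,A,P,r,\gamma)$ be a finite Markov decision process (MDP) with $|A|\ge2$, transition probabilities $P_{ass'}$, rewards $r_{sa}\ge0$, and discount factor $\gamma\in(0,1)$. For $\tau>0$, the regularized value of a policy $\pi$ is
\[
(v_\pi)_s=\E\Big[\sum_{k\ge0}\gamma^k(r_{s_ka_k}-\tau\log\pi_{s_ka_k})\ \Big|\ s_0=s\Big].
\]
One policy $\pi^*$ maximizes all entries at once, and its value is denoted by $v^*$. We regard $P$ and $K$ as maps from $\mathbb R^S$ to $\mathbb R^{S\times A}$, with $(Pv)_{sa}=\sum_{s'}P_{ass'}v_{s'}$ and $(Kv)_{sa}=v_s-\gamma(Pv)_{sa}$.

\subsection{Primal-dual formulation}
For positive $u\in\mathbb R^{S\times A}$, put $w_s=\tilde u_s=\sum_au_{sa}$ and $\pi_{sa}=u_{sa}/w_s$. Starting from the regularized linear program of \cite{NJG}, Li, Yu, Ying, and Dhillon \cite{LYYD} proposed the problem
\begin{equation}\label{eq:pd}
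\min_v\max_u\ \frac\alpha2\|v\|^2+\ip{u}{r-Kv}-\tau\ip{u}{\log\pi},\qquad\alpha>0.
\end{equation}
Replacing $(v,r,u)$ by $(\tau v,\tau r,\alpha\tau u)$ removes both parameters from the problem and from the methods below. We therefore \textbf{take $\alpha=\tau=1$}, so that rewards and values are measured in units of $\tau$.

By \cite[Theorem 2.1]{LYYD}, problem \eqref{eq:pd} has a unique saddle point $(v^*,u^*)$, the policy of $u^*$ is $\pi^*$, and
\begin{equation}\label{eq:opt}
\log\pi^*=r-Kv^*,\qquad v^*=K^\T u^*=w^*-\gamma P^\T u^*.
\end{equation}
Write $\bar f_s=\sum_a\pi_{sa}f_{sa}$. The interpolating natural gradient ascent descent (INGAD) of \cite{LYYD} is the flow
\begin{equation}\label{eq:flow}
\dot v=K^\T u-v,\qquad \tfrac{d}{dt}\log u=g-c\bar g,\qquad g=r-Kv-\log\pi,
\end{equation}
and its implementation with learning rate $\eta$ is
\begin{equation}\label{eq:alg}
v^+=(1-\eta)v+\eta K^\T u,\qquad \log u^+=\log u+\eta(g-c\bar g),\qquad g=r-Kv^+-\log\pi.
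\end{equation}
The choice $c=0$ is the standard method (NGAD). The range considered in \cite{LYYD} is $0\le c<1$. We allow every $c<1$ and write $\beta=1-c$.

For $p\ge0$ and $p'>0$, let $\KL(p,p')=\sum_i(p_i\log(p_i/p'_i)-p_i+p'_i)$. Define
\[
H(u,u')=\sum_sw_s\KL(\pi_s,\pi'_s),\qquad B(u,u')=H(u,u')+\beta^{-1}\KL(w,w').
\]
We measure the error by the Lyapunov function of \cite{LYYD},
\[
L=\tfrac12\|v-v^*\|^2+B(u^*,u),
\]
which controls both the value and the policy.

The main theorems of \cite{LYYD} state that the flow converges from every starting point, and exponentially fast near the solution. They give no value for the exponent and do not cover \eqref{eq:alg}. The acceleration due to $c>0$ is observed there numerically, and the analysis with finitely many samples is left open.

\subsection{Contributions}
Our bounds involve two condition numbers $\kappa$ and $\Lambda$, defined in Section \ref{sec:cond}, and the exponent $\lambda=\min\{1,(1-c)\kappa\}$.
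\begin{itemize}
\item From every starting point, the flow converges with an exponent of order $\lambda$ after an explicit transient (Theorem \ref{thm:flow}). This order is exact for every MDP (Theorem \ref{thm:lower}). Its worst case over MDPs is of order $\min\{1,(1-c)(1-\gamma)\}$, with no dependence on $|S|$, $|A|$, $\alpha$, or $\tau$.
\item The iteration \eqref{eq:alg} converges globally under an explicit polynomial condition on $\eta$ (Theorem \ref{thm:alg}). After one change of learning rate, it needs $O(\sqrt\Lambda\,\lambda^{-1}\log(1/\epsilon))$ further steps to reach accuracy $\epsilon$. No constant learning rate improves this order for any MDP. Neither the transient nor the learning rate can be made independent of the starting point (Proposition \ref{prop:neg}).
\item The best parameter is $c=1-1/\kappa$. For $\kappa\ge1$ it gains a factor of order $\sqrt\kappa$ over NGAD. For $\kappa<1$ it is negative, and positive $c$ is harmful (Corollary \ref{cor:acc}).
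\item With $N$ rounds of sampled transitions, the last iterate satisfies $L_N=\widetilde O(1/N)$ (Theorem \ref{thm:sample}). The averaged value iterate attains the minimax order $((1-\gamma)^3N)^{-1/2}$ in its leading error term (Theorem \ref{thm:avg}).
\end{itemize}

\subsection{Related work}
The closest later work is that of Wolter and Sutter \cite{WS}. They apply a two-timescale projected gradient method to \eqref{eq:pd} and obtain a last-iterate mean-square rate $\widetilde O(k^{-2/3})$ along one trajectory, on an event where visit counts grow linearly. Theorem \ref{thm:sample} gives the exponent $1$ under such a condition, with one timescale and no projection. Their updates are asynchronous, whereas each step here updates all coordinates.

Stochastic primal-dual methods for unregularized MDPs are analyzed in \cite{W,JS}. The bound in \cite{JS} is $\widetilde O(|S||A|(1-\gamma)^{-4}\epsilon^{-2})$ samples, for an $\epsilon$-optimal policy rather than a value estimate. Last-iterate results for constrained MDPs, such as \cite{LLCV}, concern a different saddle point problem. Value iteration and natural policy gradient \cite{CCCWC} have better worst-case iteration counts than those proved here. Our deterministic lower bounds concern INGAD only.

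For min-max problems with partial curvature, local rates are studied in \cite{ZWLG,WC}, and global rates for smooth Euclidean problems in \cite{DH}. These results do not give global bounds in the entropic geometry of \eqref{eq:flow}.

Several of our tools have earlier sources. Adding a cross term to a Lyapunov function is the method of hypocoercivity \cite{V}. Our averaged dual variable is modeled on accelerated mirror descent \cite{KBB}. Modified energies for alternating mirror descent appear in \cite{WTP}. Inequality \eqref{eq:key} extends a comparison of relative entropies of occupancy measures \cite[Lemma A.1]{MN}. Theorem \ref{thm:avg} uses iterate averaging \cite{PJ}, together with the variance argument and the type of hard instance in \cite{AMK}.

\subsection{Notations}
The norm $\|\cdot\|$ is Euclidean for vectors and spectral for matrices. Scalar functions and products of vectors act entrywise, and a vector indexed by $S$ is extended to $S\times A$ as a constant in $a$. The letter $C$ denotes an absolute constant that may change between occurrences, and $\widetilde O$ hides logarithms. We set
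\begin{gather*}
x=v-v^*,\quad \ell=\log(\pi/\pi^*),\quad \osc f=\max_{s,a,a'}|f_{sa}-f_{sa'}|,\quad \phi(t)=e^t-1-t,\\
\beta_+=\max\{1,\beta\},\quad b=\max\{\beta^2,\beta^{-1}\},\quad \rho=\max r+\log|A|,\quad \vm=\min_sv^*_s,\quad W=\|u^*\|_1.
\end{gather*}
Let $P_*$ be the transition matrix of $\pi^*$ and $K_*=I-\gamma P_*$. Comparison with the uniform policy and \eqref{eq:opt} give
\begin{equation}\label{eq:size}
\frac{\log2}{1-\gamma}\le v^*_s\le\frac{\rho}{1-\gamma},\qquad w^*\ge v^*,\qquad W=\frac{\|v^*\|_1}{1-\gamma}.
\end{equation}

\subsection{Contents}
Section \ref{sec:flow} treats the flow. Section \ref{sec:alg} treats the iteration, the lower bounds, and the choice of $c$. Section \ref{sec:sample} treats sampled transitions, and Section \ref{sec:concl} lists what remains open. The longer proofs are in Section \ref{sec:proofs}.

\section{Convergence rate of the flow}\label{sec:flow}

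\subsection{Condition numbers}\label{sec:cond}
Define symmetric matrices $G\succ0$ and $V\succeq0$ by
\[
z^\T Gz=\sum_sw_s^*(K_*z)_s^2,\qquad z^\T Vz=\sum_sw_s^*\,\Var_{a\sim\pi_s^*}\big[(Kz)_{sa}\big],
\]
and put
\[
\kappa=\min_{z\ne0}\frac{z^\T Gz}{z^\T(I+V)z},\quad \lambda=\min\{1,\beta\kappa\},\quad \Lambda=\|I+V+\beta G\|,\quad \mu=\min\{1,\beta\}\min_s\frac{v_s^*}{w_s^*}.
\]
The number $\kappa$ does not depend on $c$. The number $\mu$ enters only the transient and the bounds with samples.

\begin{lemma}\label{lem:kappa}
Every MDP satisfies $G\succeq(1-\gamma)(\vm I+V)$, and hence $\kappa\ge(1-\gamma)/2$. For each $\gamma\ge1/2$, there is a two-state MDP with $\kappa\le6(1-\gamma)$.
\end{lemma}

\subsection{A strict Lyapunov function}
Along the flow, $\dot L=-\|x\|^2-J$ with $J=H(u,u^*)+H(u^*,u)$. This dissipation vanishes whenever $v=v^*$ and $\pi=\pi^*$, whatever the value of $w$. To recover the missing directions, we introduce a running average of the dual variable:
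\[
\dot m=u-m\quad\text{for the flow},\qquad m^+=(1-\eta)m+\eta u\quad\text{for the iteration},\qquad m_0=u^*.
\]
It is used only in the analysis. With $y=K^\T(m-u^*)$ and $q=x-y$, define
\begin{align*}
\Phi&=2\|x\|^2+\|q\|^2+3B(u^*,u)+B(m,u)+2H(m,u^*),\\
\D&=\|x\|^2+\|q\|^2+J+B(m,u)+H(m,u^*).
\end{align*}
Then $\Phi\ge3L$ at all times, and $\Phi_0\le6L_0$ at the start.

\begin{lemma}\label{lem:diss}
Along the flow, $\dot\Phi\le-\D$.
\end{lemma}

\begin{lemma}\label{lem:coer}
For all $v$ and all positive $u,m$,
\[
C\D\ge\min\{\vm^2,\mu\Phi\}\qquad\text{and}\qquad C\D\ge\min\{1,\lambda\Phi\}.
\]
\end{lemma}

Both lemmas are proved in Section \ref{sec:proofs}. They yield the first main result.

\begin{theorem}\label{thm:flow}
For every MDP, every $c<1$, and every starting point, the flow \eqref{eq:flow} satisfies
\[
L(t)\le CL_0\exp\Big(-\lambda\Big(\frac tC-T_0\Big)\Big),\qquad
T_0=\min\Big\{L_0,\ \frac{L_0}{\vm^2}+\frac1\mu\log\frac{2\vm}{\mu}\Big\},
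\]
for all $t\ge0$.
\end{theorem}

\begin{proof}
Since $\Phi$ does not increase, $(v,u)$ stays in a compact subset of its domain, and the solution is global. Let $t_1$ be the first time with $\Phi\le1/\lambda$. The second inequality of Lemma \ref{lem:coer} gives $t_1\le CL_0$.

By the first inequality, $\Phi$ decreases at speed at least $\vm^2/C$ until it reaches $\vm^2/\mu$, and then exponentially with exponent at least $\mu/C$. As $1/\lambda\ge1$, this gives $t_1\le C(L_0/\vm^2+\mu^{-1}\log(2\vm/\mu))$. Thus $t_1\le CT_0$. After time $t_1$ we have $\dot\Phi\le-\lambda\Phi/C$, and the claim follows.
\end{proof}

\section{The discrete iteration}\label{sec:alg}

\subsection{Global convergence}
Throughout the rest of the paper, $R>0$ is any number with
\begin{equation}\label{eq:R}
L_0\le R^2,\qquad \osc\ell_0\le R.
\end{equation}

\begin{theorem}\label{thm:alg}
There is an absolute constant $C_0$ with the following property. For every MDP, every $c<1$, and every starting point, if
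\begin{equation}\label{eq:step}
\frac1\eta\ge C_0\Big(\sqrt\Lambda+bR(\sqrt W+R)\Big),
\end{equation}
then the iterates of \eqref{eq:alg} satisfy $L_k\le CL_0\exp(-\lambda(\eta k/C-T_0))$ for all $k\ge0$.
\end{theorem}

Near the solution, \eqref{eq:step} allows $\eta$ of order $\Lambda^{-1/2}$, which is the order of the stability limit.

\begin{corollary}\label{cor:two}
Take $\eta$ as in \eqref{eq:step} for
$\lceil C\eta^{-1}(T_0+\lambda^{-1}\log(2+bR\sqrt W))\rceil$
steps, and then switch to $\eta=1/(4C_0\sqrt\Lambda)$. For $\epsilon\le1$, we have $L\le\epsilon$ after $C\sqrt\Lambda\,\lambda^{-1}\log(2/\epsilon)$ further steps.
\end{corollary}

\begin{proof}
Let $R_1=1/(b\sqrt W)$. Halfway through the first phase, $L\le R_1^2/32$, and this bound persists. By \eqref{eq:osc} below, $\osc\ell\le R_1$ at the end of that phase. Since $bR_1(\sqrt W+R_1)\le3$, Theorem \ref{thm:alg} applies again with $R_1$ and the new learning rate, and now $T_0\le R_1^2\le2$.
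\end{proof}

\begin{remark}\label{rem:cold}
Let $\Omega=\rho/(1-\gamma)$, and start from $v_0=0$ and $u_0\equiv\Omega/((1-\gamma)|A|)$. By \eqref{eq:opt} and \eqref{eq:size}, $\osc\ell_0\le\Omega$ and $W\le|S|\Omega/(1-\gamma)\le|S|\Omega^2/\log|A|$. Moreover,
\[
L_0\le\tfrac12|S|\Omega^2+W\log|A|+\beta^{-1}\big(W\log|S|+|S|\Omega/(1-\gamma)\big).
\]
So $R^2=C|S|\Omega^2(1+\beta^{-1}\log(2|S|))$ is admissible. We also have $\Lambda\le C\beta_+W$ and $\mu^{-1}\le bW/\vm$. Hence a valid learning rate can be computed from the data, and all bounds are polynomial in $|S|$, $\rho$, $(1-\gamma)^{-1}$, and $b$. None involves $\min\pi^*_{sa}$, which can be exponentially small. If the rewards are shifted so that $\min r\ge\frac12\max r$, then $\vm\ge\Omega/2$ and $T_0=\widetilde O(|S|/(1-\gamma))$ for fixed $c$.
\end{remark}

\subsection{Lower bounds}

\begin{theorem}\label{thm:lower}
For every MDP and every $c<1$, the following hold at $(v^*,u^*)$.
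\begin{enumerate}
\item[(a)] The Jacobian of the flow has an eigenvalue with real part at least $-8\lambda$.
\item[(b)] For every $\eta>0$, the Jacobian of \eqref{eq:alg} has spectral radius at least $1-23\lambda/\sqrt\Lambda$.
\end{enumerate}
\end{theorem}

The Hessian of $L$ at the solution is positive definite. So if $L_k\le C'\vartheta^kL_0$ holds near the solution for some $C'$, differentiation there shows that $\sqrt\vartheta$ is at least the spectral radius. The same argument applies to the flow. The rates in Theorem \ref{thm:flow} and Corollary \ref{cor:two} are therefore optimal up to absolute constants, for each MDP separately.

One might hope to remove $T_0$, or to remove $R$ from \eqref{eq:step}. Both are impossible.

\begin{proposition}\label{prop:neg}
Let $\gamma\in(0,1)$ and $c<1$.
\begin{enumerate}
\item[(a)] For every one-state MDP with equal rewards, there are starting points with arbitrarily large $L_0$ from which the flow satisfies $L(t)\ge L_0/2-\vm^2t$.
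\item[(b)] There is a two-state MDP on which, for every $\eta\in(0,1]$, the iteration \eqref{eq:alg} is unbounded from some starting point.
\end{enumerate}
\end{proposition}

Part (a) also shows that the coefficient $\vm^{-2}$ in $T_0$ has the right order.

\subsection{Choice of the metric}
The exponent $\lambda$ does not increase with $c$. Any gain from $c>0$ must therefore come from a larger stable learning rate. By the results above, the number of steps per unit decrease of $\log L$, at the best learning rate, has order
\[
n(c)=\sqrt\Lambda/\lambda.
\]

\begin{corollary}\label{cor:acc}
The function $n$ is minimized at $c^\star=1-1/\kappa$, and $\|G\|/\kappa\le n(c^\star)^2\le2\|G\|/\kappa$.
\begin{enumerate}
\item[(a)] If $\kappa\ge1$, then $\sqrt{\kappa/2}\le n(0)/n(c^\star)\le\sqrt{2\kappa}$.
\item[(b)] If $\kappa\le1$, then $n(c)\ge n(0)/\sqrt{1-c}$ for $0\le c<1$, while $n(c^\star)\le\sqrt\kappa\,n(0)$.
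\end{enumerate}
\end{corollary}

\begin{proof}
For $\beta\le1/\kappa$, the quantity $\sqrt\beta\,n=\kappa^{-1}\|G+(I+V)/\beta\|^{1/2}$ is nonincreasing in $\beta$. For $\beta\ge1/\kappa$, the quantity $n^2=\Lambda$ is nondecreasing in $\beta$. In this range $I+V\preceq\beta G$, so $\beta\|G\|\le\Lambda\le2\beta\|G\|$. All the claims follow.
\end{proof}

Both cases occur. Lemma \ref{lem:kappa} gives case (b) for $\gamma$ near $1$. For case (a), fix an MDP with positive rewards and a unique unregularized optimal action in each state, and let $\tau\to0$. In our units, $v^*$ and $w^*$ have order $1/\tau$. The suboptimal actions have exponentially small probability, so $V\to0$. By Lemma \ref{lem:kappa}, $\kappa$ and $\|G\|$ have order $1/\tau$. Thus $1-c^\star=\Theta(\tau)$, and interpolation reduces $n$ from $\Theta(\tau^{-1/2})$ to $\Theta(1)$.

\section{Random samples}\label{sec:sample}
We now replace $P$, in both updates of step $k$ of \eqref{eq:alg}, by a random transition tensor $\hat P_k$. This is the sample version of INGAD in \cite{LYYD}, with a constant learning rate. Let $\mathcal F_k$ be the history before this step, and let $\|\cdot\|_{\rm row}$ be the largest $\ell_1$ norm of a row. Take $R\ge1$ satisfying \eqref{eq:R}, and put
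\[
U=b(W+R^2),\qquad\sigma^2=bU^3,\qquad\mu_R=\min\{\mu,\vm^2/R^2\}.
\]

\begin{theorem}\label{thm:sample}
There is an absolute constant $C_1$ with the following property. Let $N\ge1$, $\nu\ge0$, and $\delta\in(0,1)$, and suppose that
\[
\epsilon_\infty:=C_1\eta\sigma^2\big(\nu+\log(2N/\delta)\big)/\mu_R\le R^2.
\]
Then, outside an event of probability at most $\delta$, the bias condition
\begin{equation}\label{eq:bias}
\big\|\E[\hat P_k\mid\mathcal F_k]-P\big\|_{\rm row}^2\le\nu/(k+1)\qquad(k<N)
\end{equation}
implies that $L_k\le4R^2e^{-\eta\mu_Rk/C_1}+\epsilon_\infty$ for all $k\le N$.
\end{theorem}

The choice $\eta=C_1\log N/(\mu_RN)$ gives
\[
L_N\le C\sigma^2\mu_R^{-2}\big(\nu+\log(2N/\delta)\big)\frac{\log N}{N}
\]
as soon as the right side is at most $R^2$. Unbiased samples have $\nu=0$.

The theorem also covers the empirical tensor of a growing replay buffer along one trajectory. Suppose that every state-action pair has been visited at least $pk$ times at each time $k\ge k_1\ge1$. The Azuma--Hoeffding inequality, with a union bound over pairs, subsets of $S$, and visit counts, gives \eqref{eq:bias} with $\nu=C(k_1+p^{-1}(|S|+\log(|A|N/\delta)))$ outside an event of probability $\delta$.

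In the \emph{generative model}, each row of $\hat P_k$ is the indicator of an independent draw from the corresponding row of $P$.

\begin{theorem}\label{thm:avg}
In the generative model, let $N$ be even, $\eta=N^{-2/3}$, and $v_{\rm avg}=\frac2N\sum_{k=N/2+1}^Nv_k$.
\begin{enumerate}
\item[(a)] There is a polynomial $Q$ in $|S|$, $\rho$, $(1-\gamma)^{-1}$, $b$, and $R$ such that, if $N^{1/3}\ge Q\log(2N/\delta)$, then with probability at least $1-\delta$,
\[
\|v_{\rm avg}-v^*\|_\infty\le C\rho\sqrt{\frac{\log(2|S|/\delta)}{(1-\gamma)^3N}}+\frac{Q\log(2N/\delta)}{N^{2/3}}.
\]
\item[(b)] Let $\gamma\ge1/2$, $\rho\ge3\log|A|$, and $N\ge(1-\gamma)^{-1}$. For every estimator of $v^*$ based on $\hat P_0,\dots,\hat P_{N-1}$, there is an MDP with these $\gamma$, $\rho$, and $|A|$ on which its error is at least $\rho/(C\sqrt{(1-\gamma)^3N})$ with probability at least $1/4$.
\end{enumerate}
\end{theorem}

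\section{Conclusion and discussion}\label{sec:concl}
We determined the convergence rate of INGAD up to absolute constants for every MDP, in continuous and in discrete time, and obtained the best interpolation parameter. We also gave finite-sample bounds with the optimal power of $N$.

We do not claim sharpness for the term $\mu^{-1}\log(2\vm/\mu)$ in the transient, for the dependence on $R$, $W$, and $b$ in \eqref{eq:step}, or for the polynomial factors in Section \ref{sec:sample}. In particular, Theorem \ref{thm:avg} is optimal only for large $N$. The best values of $c$ and $\eta$ depend on the solution through $\kappa$ and $\Lambda$, and it would be useful to estimate them during the run.

\section{Proofs}\label{sec:proofs}

\subsection{Preliminaries}
We use the following elementary inequalities, for $p\ge0$, $p'>0$, and real $t$:
\begin{gather}
(p-p')t\le\KL(p,p')+p'\phi(t),\qquad(\sqrt p-\sqrt{p'})^2\le\KL(p,p')\le(p-p')^2/p',\label{eq:fen}\\
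t^2\le(2+|t|)\phi(t),\qquad e^tt^2\le C(1+t^2)\phi(t),\qquad\phi(t)\le t^2\ \text{ if }|t|\le1.\label{eq:phi}
\end{gather}
The chain rule gives $\KL(u,u')=H(u,u')+\KL(w,w')\le\beta_+B(u,u')$. By \eqref{eq:fen} and Cauchy--Schwarz,
\begin{equation}\label{eq:l1}
\|u-u'\|_1\le2\sqrt{\beta_+\|u'\|_1B'}+\beta_+B'\qquad\text{for }B'\in\{B(u,u'),B(u',u)\}.
\end{equation}

The function $B$ is the Bregman divergence of $\psi(u)=\ip u{\log\pi}+\beta^{-1}\sum_s(w_s\log w_s-w_s)$, and $\nabla\psi(u)=\log\pi+\beta^{-1}\log w$. The inverse Hessian of $\psi$ has blocks $\operatorname{diag}(u_s)-cu_su_s^\T/w_s$. Its quadratic form is
\[
\|f\|_u^2=\sum_sw_s\big(\Var_{\pi_s}f_s+\beta\bar f_s^2\big).
\]
Thus $\psi$ is convex. Both $B$ and $H$ are convex in their first argument. Taylor's formula and Cauchy--Schwarz give
\begin{equation}\label{eq:dual}
|\ip f{u'-u''}|\le\sqrt{2B(u',u'')}\max_{u\in[u',u'']}\|f\|_u.
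\end{equation}
The partial derivatives of $\|f\|_u^2$ in $u$ are $f_{sa}^2-c(2f_{sa}\bar f_s-\bar f_s^2)$, which are bounded by $4\beta_+\|f\|_\infty^2$. Since $\|Kz\|_{u^*}^2=z^\T(V+\beta G)z$ and $\|Kz\|_\infty\le2\|z\|$, we obtain
\begin{equation}\label{eq:smooth}
\|Kz\|_u^2\le(\Lambda+16\beta_+\|u-u^*\|_1)\|z\|^2,\qquad\Lambda\le C\beta_+W.
\end{equation}

\subsection{Proof of Lemma \ref{lem:kappa}}
Let $f=K_*z$. The variance of $\gamma z_{s'}$ for $s'\sim P_*(s,\cdot)$ is the $s$-th entry of
\begin{equation}\label{eq:var}
\Sigma(z)=\gamma^2P_*(z^2)-(z-f)^2.
\end{equation}
By the law of total variance and the identity $\gamma P_*^\T w^*=w^*-v^*$,
\[
z^\T Vz\le\ip{w^*}{\Sigma(z)}=\ip{w^*}{\gamma z^2-(z-f)^2}-\gamma\ip{v^*}{z^2}\le\frac{\gamma}{1-\gamma}z^\T Gz-\gamma\vm\|z\|^2.
\]
Dividing by $\gamma$ proves the matrix inequality. The bound on $\kappa$ follows from $\vm\ge1/2$.

For the example, take two states and the actions ``stay'' and ``switch'', with rewards $\log\frac{1+\gamma}{1-\gamma}$ and $0$. By symmetry, $v^*$ is constant, so $\pi^*$ switches with probability $(1-\gamma)/2$. For $z=(1,-1)$, we have $K_*z=(1-\gamma^2)z$, and the variance over actions is $\gamma^2(1-\gamma^2)$ in each state. Hence $\kappa\le(1-\gamma^2)/\gamma^2\le6(1-\gamma)$. \qed

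\subsection{Proof of Lemma \ref{lem:diss}}
We prove a one-step inequality that also serves for the discrete theorems. Consider a step of \eqref{eq:alg} with $0<\eta\le1$, in which $K$ may be replaced by an estimate $\hat K$. Put
\[
\Delta=x^+-x,\quad\xi=(\hat K-K)^\T u,\quad\xi'=(\hat K-K)v^+,\quad\zeta_s=\log\sum_a\pi_{sa}e^{\eta(g_{sa}-\bar g_s)}.
\]
From \eqref{eq:opt} and the update rule,
\begin{gather}
\Delta=\eta\big(K^\T(u-u^*)-x+\xi\big)=\eta\big(K^\T(u-m)-q+\xi\big),\qquad q^+=(1-\eta)q+\eta\xi,\label{eq:xup}\\
g=-Kx^+-\ell-\xi',\qquad\log(w^+/w)=\eta\beta\bar g+\zeta,\qquad\nabla\psi(u^+)-\nabla\psi(u)=\eta g+\tfrac c\beta\zeta.\label{eq:uup}
\end{gather}
Also, $\ell^+-\ell-\eta g$ is constant in $a$. Each $\ell_s$ has both a nonnegative and a nonpositive entry. Therefore
\begin{equation}\label{eq:osc}
\osc\ell^+\le(1-\eta)\osc\ell+2\eta(\|x^+\|+\|\xi'\|_\infty),\qquad\|\ell\|_\infty\le\osc\ell.
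\end{equation}

\begin{lemma}\label{lem:step}
We have $\Phi^+-\Phi\le-\eta\D-2\|\Delta\|^2+4B(u,u^+)+\mathcal Z+\mathcal R+\eta\mathcal N$, where
\begin{align*}
\mathcal Z&=\tfrac c\beta\ip\zeta{4(w-w^*)-(\tilde m^+-w^*)},\\
\mathcal R&=C\eta(\|x\|+\|q\|+\|\Delta\|)(\|\Delta\|+\|q^+-q\|)+\|q^+-q\|^2,\\
\mathcal N&=\ip\xi{4x^++2q}+\ip{\xi'}{m^+-u^*-4(u-u^*)}.
\end{align*}
\end{lemma}

\begin{proof}
Write $\Phi=4L+X+2H(m,u^*)+\|q\|^2$, where
\[
X=B(m,u)-B(u^*,u)=\psi(m)-\psi(u^*)-\ip{\nabla\psi(u)}{m-u^*}.
\]
We have $\frac12\|x^+\|^2-\frac12\|x\|^2=\ip\Delta{x^+}-\frac12\|\Delta\|^2$. The three-point identity gives
\[
B(u^*,u^+)-B(u^*,u)=B(u,u^+)+\ip{\eta g+\tfrac c\beta\zeta}{u-u^*}.
\]
In the sum of these two identities, the terms $\pm\eta\ip{Kx^+}{u-u^*}$ cancel. Since $\ip\ell{u-u^*}=J$,
\[
L^+-L=-\eta\ip x{x^+}-\tfrac12\|\Delta\|^2-\eta J+B(u,u^+)+\tfrac c\beta\ip\zeta{w-w^*}+\eta\ip\xi{x^+}-\eta\ip{\xi'}{u-u^*}.
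\]

Convexity gives $B(m^+,u)\le(1-\eta)B(m,u)$. Updating first $m$ and then $u$, we find
\[
X^+-X\le-\eta B(m,u)+\eta\ip{x^+}{x^+-q^+}+\eta\ip{\ell+\xi'}{m^+-u^*}-\tfrac c\beta\ip\zeta{\tilde m^+-w^*}.
\]
Here $\ip\ell{m-u^*}=H(m,u^*)-H(m,u)+H(u^*,u)$, so that $\ip\ell{m^+-u^*}\le H(m,u^*)+J$. Finally,
\begin{align*}
H(m^+,u^*)-H(m,u^*)&\le\eta\big(J-H(m,u^*)\big),\\
\|q^+\|^2-\|q\|^2&=-2\eta\|q\|^2+2\eta\ip q\xi+\|q^+-q\|^2.
\end{align*}

Add these four estimates with weights $4,1,2,1$. The terms in $J$, $B(m,u)$, and $H(m,u^*)$ each have coefficient $-\eta$. Up to $\mathcal R$, the remaining terms in $x$ and $q$ alone are $-\eta(3\|x\|^2+\ip xq+2\|q\|^2)$, which is at most $-\eta(\|x\|^2+\|q\|^2)$.
\end{proof}

For $\hat K=K$ and a fixed point $(v,u,m)$, every term on the right except $-\eta\D$ is $O(\eta^2)$. The step agrees with the flow to first order. Dividing by $\eta$ and letting $\eta\to0$ proves Lemma \ref{lem:diss}. \qed

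\subsection{Proof of Lemma \ref{lem:coer}}
The definitions give
\begin{equation}\label{eq:miss}
\Phi\le3\D+3\beta^{-1}\KL(w^*,w),\qquad\|y\|^2\le2\D,\qquad\KL(\tilde m,w)\le\beta\D.
\end{equation}
We may assume that $\D\le\vm^2/8$, since both inequalities are immediate otherwise. Then $|y|\le v^*/2$ entrywise.

Let $w'>0$ be arbitrary and put $\omega=\log(w'/w^*)$. Apply \eqref{eq:fen} to $(m_{sa},u^*_{sa},\omega_{s'})$ and sum with weights $\gamma P_{ass'}$. Since $\gamma P^\T u^*=w^*-v^*$,
\[
\gamma\ip{P^\T(m-u^*)}\omega\le\gamma H(m,u^*)+\gamma\KL(\tilde m,w^*)+\KL(w^*,w')-\ip{v^*}{\phi(\omega)}.
\]
We also have $\ip{\tilde m-w^*}\omega=\KL(\tilde m,w^*)+\KL(w^*,w')-\KL(\tilde m,w')$. The difference of the two left sides is $\ip y\omega$. By \eqref{eq:fen} with $p'=v_s^*/2$ and $p=p'+y_s$,
\[
\ip y\omega\le\tfrac12\ip{v^*}{\phi(\omega)}+2\|y\|^2/\vm.
\]
Combining these three relations yields
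\begin{equation}\label{eq:key}
(1-\gamma)\KL(\tilde m,w^*)+\tfrac12\ip{v^*}{\phi(\omega)}\le\frac{2\|y\|^2}{\vm}+H(m,u^*)+\KL(\tilde m,w').
\end{equation}

\emph{First inequality.} Take $w'=w$. The right side of \eqref{eq:key} is at most $C\beta_+\D$. Hence $\beta^{-1}\KL(w^*,w)=\beta^{-1}\ip{w^*}{\phi(\omega)}\le C\D/\mu$, and \eqref{eq:miss} gives $\mu\Phi\le C\D$.

\emph{Second inequality.} We may assume that $\D$ is below a small absolute constant, and in particular that $\D\le1/4$. Take $w'=\tilde m$ in \eqref{eq:key}. Since $(1-\gamma)w_s^*\ge\log2$, we get $\KL(\tilde m_s/w_s^*,1)\le C\D$ for every $s$. Therefore $w^*/2\le\tilde m\le2w^*$.

Put $d=\tilde m/w^*-1$ and $\chi^2=\ip{w^*}{d^2}$. We claim that $\chi^2\le9\D/\kappa$, and may assume $\chi>0$. Let $z=K_*^{-1}d$ and $f=d-Kz$. Then $f$ has mean zero under each $\pi_s^*$, and
\[
\ip{u^*}{f^2}=z^\T Vz,\qquad\|z\|^2+z^\T Vz\le\chi^2/\kappa,\qquad\|f\|_\infty\le2\|z\|,\qquad\chi^2=\ip yz+\ip mf.
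\]
Set $t=\sqrt{\kappa\D}/\chi$, so that $t\|f\|_\infty\le1$. Apply \eqref{eq:fen} to the policy of $m$ and $\pi^*$ in each state, and use \eqref{eq:phi} and $\tilde m\le2w^*$. This gives $t\ip mf\le H(m,u^*)+2t^2z^\T Vz$. Also $t\ip yz\le\frac14\|y\|^2+t^2\|z\|^2$. Hence
\[
t\chi^2\le\D+2t^2\chi^2/\kappa=3\D,
\]
which is the claim.

It remains to pass from $\tilde m$ to $w$. We have
\[
\KL(w^*,w)=\KL(w^*,\tilde m)+\KL(\tilde m,w)+\ip{\tilde m-w^*}{\log(w/\tilde m)}.
\]
Bound the last term by \eqref{eq:fen} with $p=2\tilde m_s-w_s^*\ge0$ and $p'=\tilde m_s$. Then
\[
\KL(w^*,w)\le2\KL(\tilde m,w)+2\sum_s\frac{(\tilde m_s-w_s^*)^2}{\tilde m_s}\le2\beta\D+\frac{36\D}\kappa.
\]
By \eqref{eq:miss}, $\lambda\Phi\le C\D$. \qed

\subsection{Proof of Theorem \ref{thm:alg}}
We first expand the exponential update.

\begin{lemma}\label{lem:exp}
Suppose that $\eta b\|g\|_\infty$ is below a small absolute constant, and put $\varepsilon=\eta\beta_+\|g\|_\infty$. Then $0\le\zeta_s\le\eta^2\Var_{\pi_s}g_s$, and
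\begin{gather*}
B(u,u^+)=\tfrac12\eta^2\|g\|_u^2(1+O(\varepsilon)),\qquad\ip g{u^+-u}=\eta\|g\|_u^2(1+O(\varepsilon)),\\
|\ip f{u^+-u}|\le C\eta\|f\|_u\|g\|_u+C\eta^2\|f\|_\infty\|g\|_u^2\qquad\text{for every }f.
\end{gather*}
\end{lemma}

\begin{proof}
Fix a state, and let $\E$ be the mean under its policy. Put $\hat g=g-\bar g$ and $t=\eta\beta\bar g+\zeta$. Then
\[
\zeta=\log(1+\E\phi(\eta\hat g))=\tfrac12\eta^2\E\hat g^2\,(1+O(\varepsilon)),\qquad t=O(\varepsilon).
\]
The contributions of this state to $B(u,u^+)$ and to $\ip f{u^+-u}$ are, respectively,
\[
w\big(\zeta+\phi(t)/\beta\big)\qquad\text{and}\qquad w\big((e^t-1)\bar f+e^{t-\zeta}\,\E[(f-\bar f)(e^{\eta\hat g}-1)]\big).
\]
Both $\eta|\bar g|\zeta$ and $\zeta^2/\beta$ are $O(\varepsilon)\eta^2\E\hat g^2$; for the latter we use $\eta\|g\|_\infty\le\beta$. Expanding $\phi(t)$ and the exponentials gives the two identities. Cauchy--Schwarz gives the last bound.
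\end{proof}

Put
\[
F=R(\sqrt W+R),\qquad\Gamma=\sqrt\Lambda+bF,\qquad\Lambda'=\Lambda+\beta_+^2F.
\]
Then $\eta\Gamma\le1/C_0$. The constants below do not depend on $C_0$, which is chosen last. From $R\le CF$ and $\Lambda\le C\beta_+W$, we obtain
\begin{equation}\label{eq:gamma}
1+\beta_+R\le C\Lambda',\qquad(1+\beta_+R)\Lambda'\le C\Gamma^2.
\end{equation}
Indeed, the only mixed terms are $\beta_+R\Lambda\le C\sqrt\Lambda\,\beta_+^{3/2}F$ and $\beta_+^3RF\le Cb^2F^2$.

Define the modified function $\Psi=\Phi+Y$, where $Y=2\eta\ip{Kx}{u-u^*}$. We prove by induction that $\Phi_k\le18R^2$. Assume this up to index $k$, and drop the index $k$ from the notation.

\emph{Step 1: a priori bounds.} By \eqref{eq:l1}, $\|u_j-u^*\|_1\le C\beta_+F$ for $j\le k$. The same bound holds for $m$, which is a convex combination of these iterates and $u^*$. By \eqref{eq:smooth}, $\|Kz\|_{u'}^2\le C\Lambda'\|z\|^2$ for $u'\in[m,u]$. Then \eqref{eq:xup} and \eqref{eq:dual} give
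\begin{equation}\label{eq:delta}
\|\Delta\|^2\le C\eta^2\Lambda'\big(B(m,u)+\|q\|^2\big)\le C\eta^2\Gamma^2\min\{\Phi,\D\}.
\end{equation}
Thus $\|x^+\|\le4R$ and $\|x^+\|^2\le C\D$. By \eqref{eq:osc}, $\osc\ell\le8R$. Hence $\|g\|_\infty\le CR$, and Lemma \ref{lem:exp} applies.

Let $Z_s=\sum_a\pi_{sa}\ell_{sa}^2$. The inequalities \eqref{eq:phi} give
\begin{equation}\label{eq:Z}
Z_s\le CR^2,\qquad Z_s\le C(1+R)\KL(\pi_s,\pi_s^*),\qquad Z_s\le C(1+R^2)\KL(\pi_s^*,\pi_s).
\end{equation}
Since $\bar\ell_s=\KL(\pi_s,\pi_s^*)\le8R$, it follows that
\begin{equation}\label{eq:g}
\|\ell\|_u^2\le C(1+\beta_+R)\D,\qquad\|g\|_u^2\le2\|Kx^+\|_u^2+2\|\ell\|_u^2\le C\Lambda'\D.
\end{equation}

\emph{Step 2: the term $\mathcal Z$.} We claim that
\[
\ip{|w'-w^*|}Z\le C\beta_+F\D\qquad\text{for }w'\in\{w,\tilde m\}.
\]
If $R\le1$, then $Z_s\le C\D$ by \eqref{eq:Z} and \eqref{eq:size}, and the claim follows from $\|w'-w^*\|_1\le C\beta_+F$. If $R\ge1$, use $\tilde m_s\le2w_s+2\KL(\tilde m_s,w_s)$. The three bounds in \eqref{eq:Z} then give $\ip{w'+w^*}Z\le C\beta_+R^2\D$, which again proves the claim.

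Now $\zeta_s\le C\eta^2(\|x^+\|^2+Z_s)$, the vector $\tilde m^+$ lies between $\tilde m$ and $w$, and $|c|\beta_+/\beta\le b$. Therefore $|\mathcal Z|\le C\eta^2bF\D\le C\eta^2\Gamma\D$.

\emph{Step 3: descent.} By \eqref{eq:xup} and \eqref{eq:uup},
\[
Y^+-Y=2\|\Delta\|^2+2\eta\ip x\Delta-2\eta\ip{g+\ell}{u^+-u}.
\]
Adding this to Lemma \ref{lem:step} gives
\[
\Psi^+-\Psi\le-\eta\D+\big[4B(u,u^+)-2\eta\ip g{u^+-u}\big]-2\eta\ip\ell{u^+-u}+\mathcal Z+\mathcal R+2\eta\ip x\Delta.
\]
By Lemma \ref{lem:exp}, the leading terms in the bracket cancel. Using \eqref{eq:gamma} and \eqref{eq:g}, the bracket is at most
\[
C\eta^3\beta_+R\Lambda'\D\le C\eta^3\Gamma^2\D.
\]
The same results bound the term containing $\ell$ by $C(\eta^2\Gamma+\eta^3\Gamma^2)\D$. By \eqref{eq:delta}, the last two terms are at most $C\eta^2\Gamma\D$. For large $C_0$, we conclude that
\begin{equation}\label{eq:desc}
\Psi^+\le\Psi-\tfrac12\eta\D.
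\end{equation}

\emph{Step 4: comparison of $\Psi$ and $\Phi$.} Let $j\le k+1$ and $B_j=B(u^*,u_j)$. By \eqref{eq:l1}--\eqref{eq:smooth},
\[
|\ip{Kx_j}{u_j-u^*}|\le C\|x_j\|\sqrt{B_j}\Big(\sqrt\Lambda+\beta_+(WB_j)^{1/4}+\beta_+\sqrt{B_j}\Big).
\]
Since $\|x_j\|\le4R$, the right side is at most
\[
C\Big(\sqrt\Lambda+\beta_+(R\sqrt W)^{1/2}+\beta_+R\Big)L_j\le C\Gamma L_j.
\]
This uses no prior bound on $B_{k+1}$. For large $C_0$, we get $\frac12\Phi_j\le\Psi_j\le\frac32\Phi_j$. By \eqref{eq:desc}, $\Phi_{k+1}\le2\Psi_0\le18L_0$, which closes the induction.

Finally, Lemma \ref{lem:coer} holds with $\Psi$ in place of $\Phi$. The argument for Theorem \ref{thm:flow}, applied to \eqref{eq:desc}, shows that $\Psi_k\le1/\lambda$ after at most $CT_0/\eta$ steps. Rounding is harmless, because either this holds at $k=0$ or $T_0\ge1/C$. Afterwards, $\Psi_{k+1}\le(1-\eta\lambda/C)\Psi_k$. \qed

\subsection{Proof of Theorem \ref{thm:lower}}
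Write $\log(u/u^*)=\omega+p$, where $\omega\in\mathbb R^S$ and each $p_s$ has mean zero under $\pi_s^*$. The linearized step is
\[
x^+=(1-\eta)x+\eta K^\T\big(u^*(\omega+p)\big),\quad\omega^+=\omega-\eta\beta K_*x^+,\quad p^+=(1-\eta)p-\eta(Kx^+-K_*x^+).
\]
It is a product of two block triangular maps. Its determinant is $(1-\eta)^{|S||A|}$, and its dimension is $|S|(|A|+1)$. So its spectral radius $\varrho$ is at least $1-\eta$, and is at least $1$ if $\eta\ge2$. Assume from now on that $\eta<2$.

Eliminating $\omega$ and $p$ shows that a real $\theta\notin\{1,1-\eta\}$ is an eigenvalue whenever the symmetric matrix
\[
\mathcal M(\theta)=(\theta-1+\eta)I+\eta^2\theta\Big(\frac{\beta G}{\theta-1}+\frac V{\theta-1+\eta}\Big)
\]
is singular. For $0<h\le1/4$, we have $1-\eta h\in(1/2,1)$ and
\[
\eta^{-1}\mathcal M(1-\eta h)=(1-h)I+(1-\eta h)\Big(\frac V{1-h}-\frac{\beta G}h\Big)\succeq\frac{I+V}2-\frac{\beta G}h.
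\]
The left side is negative definite for small $h$. If $\beta\kappa\le1/8$, the right side has a nonnegative eigenvalue at $h=2\beta\kappa$. By continuity, the step then has an eigenvalue in $[1-2\eta\lambda,1)$. If $\beta\kappa>1/8$, we use $\varrho\ge1-\eta$. In both cases,
\begin{equation}\label{eq:rad}
\varrho\ge1-8\eta\lambda.
\end{equation}
The Jacobian of the step is $I+\eta\mathcal J+O(\eta^2)$, where $\mathcal J$ is the Jacobian of the flow. Letting $\eta\to0$ in \eqref{eq:rad} proves (a).

Next, $\mathcal M(\theta)$ is negative definite as $\theta\to-\infty$, while $\mathcal M(-1)\succeq-2I+\frac12\eta^2(\beta G+V)$. If $\eta^2\|\beta G+V\|\ge4$, there is therefore an eigenvalue $\theta\le-1$. Otherwise $\eta^2\Lambda<8$, and \eqref{eq:rad} proves (b), since $8\sqrt8<23$. \qed

\subsection{Proof of Proposition \ref{prop:neg}}
In both examples, $\pi^*$ is uniform, and we start from the uniform policy, which is then preserved.

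(a) Start from $v=v^*$ and $\omega:=\log(w/w^*)=-M$, where $M\ge2$. Since $v$ remains positive, $\dot\omega=-\beta(1-\gamma)x\le\beta(1-\gamma)v^*$. As $v^*=(1-\gamma)w^*$,
\[
L(t)\ge\frac{w^*}\beta(-\omega(t)-1)\ge\frac{w^*}\beta(M-1)-(v^*)^2t.
\]
The first term on the right is at least half of $L_0=w^*\phi(-M)/\beta$.

(b) Let all rewards vanish, and let every action exchange the two states. Then $K_*$ has diagonal entries $1$ and off-diagonal entries $-\gamma$. With $f=K_*x$, the iteration is
\[
f^+=(1-\eta)f+\eta K_*^2(w-w^*),\qquad\log w^+=\log w-\eta\beta f^+.
\]
Suppose that $w_s=M$ in one state, that $-\sqrt M\le\log w_{s'}\le0$ in the other, and that $\|f\|_\infty\le\sqrt M$. With constants depending on $\eta$, $\beta$, and the MDP, we get $\|f^+\|_\infty=O(M)$ and
\[
\log w^+_{s'}=2\gamma\beta\eta^2M+O(\sqrt M),\qquad\log w^+_s=-(1+\gamma^2)\beta\eta^2M+O(\sqrt M).
\]
For all large $M$, the same hypotheses hold with the states exchanged and with $M^+=w^+_{s'}\ge2M$. Starting from $v=v^*$ and $w=(M,1)$ gives divergence. \qed

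\subsection{Proof of Theorem \ref{thm:sample}}
Suppose that $\Phi_j\le13R^2$ for $j\le k$. By \eqref{eq:l1}, \eqref{eq:xup}, and \eqref{eq:osc}, the quantities $\|u\|_1$, $\|m\|_1$, $\|v\|$, $\|\xi\|$, $\|\xi'\|_\infty$, and $\|g\|_\infty$ at step $k$ are at most $CU$. Moreover, $\|\Delta\|+\|q^+-q\|\le C\eta U$. The hypothesis gives $\eta bU\le C/C_1$, so Lemma \ref{lem:exp} applies. It shows that
\[
4B(u,u^+)+\mathcal Z+\mathcal R\le C\eta^2\sigma^2.
\]
Replacing $x^+,v^+,m^+$ by $x,v,m$ changes $\mathcal N$ by at most $C\eta U^2$ and turns it into
\[
M_k=\ip{(\hat K-K)(4x+2q)}u+\ip{(\hat K-K)v}{m-u^*-4(u-u^*)}.
\]
This is a linear function of $\hat P_k-P$ with $\mathcal F_k$-measurable coefficients. By \eqref{eq:l1}, its norm with respect to $\|\cdot\|_{\rm row}$ is at most $C\sigma\sqrt{\Phi_k}$. Lemmas \ref{lem:step} and \ref{lem:coer} now give
\begin{equation}\label{eq:rec}
\Phi_{k+1}\le(1-h)\Phi_k+\eta M_k+C\eta^2\sigma^2,\qquad h=\eta\mu_R/C\le1/2,
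\end{equation}
with constants independent of $C_1$.

Put $\epsilon_k=12R^2(1-h/2)^k+\epsilon_\infty\le13R^2$. Stop at the first $k$ for which $\Phi_k>\epsilon_k$ or the inequality in \eqref{eq:bias} fails, and set $M_k=0$ from then on. For $k<n$,
\[
(1-h)^{n-1-k}\sqrt{\epsilon_k}\le2(1-h/2)^{n-1-k}\sqrt{\epsilon_n}.
\]
By the Azuma--Hoeffding inequality and a union bound, with probability at least $1-\delta$,
\[
\sum_{k<n}(1-h)^{n-1-k}\big(M_k-\E[M_k\mid\mathcal F_k]\big)\le C\sigma\sqrt{\epsilon_n\log(2N/\delta)/h}\qquad\text{for all }n\le N.
\]
By the rearrangement inequality, the conditional means contribute at most
\[
C\sigma\sqrt{\nu\epsilon_n}\sum_{j\ge0}\frac{(1-h/2)^j}{\sqrt{j+1}}\le C\sigma\sqrt{\nu\epsilon_n/h}.
\]
Iterating \eqref{eq:rec} up to any $n\le N$ not beyond the stopping time, we obtain
\[
\Phi_n\le6R^2(1-h)^n+C\sqrt{\epsilon_n\epsilon_\infty/C_1}+C\epsilon_\infty/C_1\le\epsilon_n
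\]
for large $C_1$. On this event, \eqref{eq:bias} therefore implies $\Phi_n\le\epsilon_n$ for all $n\le N$. The theorem follows from $L\le\Phi/3$. \qed

\subsection{Proof of Theorem \ref{thm:avg}}
(a) Put $\iota=\log(2N/\delta)$. Below, $Q'$ denotes a polynomial in the stated parameters that may change between occurrences, and $Q$ is chosen last. By \eqref{eq:size}, $\sigma^2/\mu_R\le Q'$. The preceding proof, with $\nu=0$, shows that with probability at least $1-\delta/3$,
\[
\Phi_k\le\epsilon:=Q'\eta\iota\le1\qquad(N/2\le k\le N).
\]
Define
\[
\Theta_{k,s}=\beta^{-1}\log(w_{k,s}/w_s^*)-\KL(\pi_s^*,\pi_{k,s}).
\]
This is the $\pi_s^*$-mean of $\nabla\psi(u_k)-\nabla\psi(u^*)$. By \eqref{eq:phi}, $\|\Theta_k\|_\infty\le Q'\sqrt\epsilon$ on the above range. Let $\mathcal E_k$ be the $S\times S$ matrix obtained by averaging $\gamma(\hat P_k-P)$ over actions with $\pi^*$. Averaging \eqref{eq:uup} in the same way gives
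\[
K_*x_{k+1}=\mathcal E_kv^*+\mathcal E_kx_k+\mathcal E_k\Delta_k+\big(\KL(\pi_s^*,\pi_{k,s})\big)_s+\frac{c}{\beta\eta}\zeta_k-\frac{\Theta_{k+1}-\Theta_k}\eta.
\]

Average this identity over $N/2\le k<N$. The third, fourth, and fifth terms on the right are at most $Q'\eta\iota$ in each coordinate. The last term telescopes to at most $Q'\sqrt\epsilon/(\eta N)$. Apply the Azuma--Hoeffding inequality to $\mathcal E_kx_k\mathbf 1_{\{\Phi_k\le\epsilon\}}$. It bounds the average of the second term by $Q'\sqrt{\epsilon\iota/N}$, with probability at least $1-\delta/3$. Since $\eta=N^{-2/3}$,
\[
\Big\|v_{\rm avg}-v^*-\frac2N\sum_{k=N/2}^{N-1}K_*^{-1}\mathcal E_kv^*\Big\|_\infty\le Q'\iota N^{-2/3}.
\]

The summands are independent and centered, with entries bounded by $\rho/(1-\gamma)^2$. The entries of $\mathcal E_kv^*$ are independent, with variances at most those of $\Sigma(v^*)$ in \eqref{eq:var}. The entries of $K_*^{-1}$ lie in $[0,(1-\gamma)^{-1}]$. Thus the variances of a summand are bounded entrywise by $(1-\gamma)^{-1}K_*^{-1}\Sigma(v^*)$.

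The vector $f=K_*v^*$ has entries in $[0,\rho]$, and $\Sigma(v^*)\le2v^*f-K_*((v^*)^2)$. Hence each variance is at most $2\rho^2/(1-\gamma)^3$. Bernstein's inequality and a union bound over states prove (a).

(b) Let state $2$ be absorbing with zero rewards. In state $1$, the first action has reward $r_1=\rho-\log|A|\ge2\log|A|$. It returns to state $1$ with probability $p\in[\gamma,(1+\gamma)/2]$ and leads to state $2$ otherwise. The other actions have zero reward and lead to state $2$. The difference $d=v_1^*-v_2^*$ satisfies
\[
d+\log|A|=\log\big(e^{r_1+\gamma pd}+|A|-1\big),\qquad\text{so that}\qquad d\ge\frac{r_1}{4(1-\gamma)}.
\]
The probability $\pi_1$ of the first action obeys $1-\pi_1\le e^{-d}\le\min\{\frac12,3(1-\gamma)\}$. Since $v_2^*$ does not depend on $p$, implicit differentiation gives
\[
\frac{\partial v_1^*}{\partial p}=\frac{\gamma\pi_1d}{1-\gamma p\pi_1}\ge\frac{\rho}{C(1-\gamma)^2}.
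\]
Compare $p=\gamma$ with $p=\gamma+\frac14\sqrt{(1-\gamma)/N}$. The two values of $v_1^*$ differ by at least $\rho/(C\sqrt{(1-\gamma)^3N})$. The laws of the observations have relative entropy at most $1/8$, and hence total variation distance at most $1/4$. Under one of the two laws, any estimator therefore errs by at least half of this difference with probability at least $3/8$. \qed

\end{document}
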